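\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\jobs}{\mathcal{J}}
\newcommand{\machs}{\mathcal{M}}
\newcommand{\hugejobs}{\mathcal{H}}

\title{Scheduling with Interval Restrictions and the Threshold $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the restricted assignment problem, every job has a size and a set of eligible machines, and we seek a schedule of minimum makespan.
We study interval restrictions, where the eligible machines of each job are consecutive in a fixed order.
Maack, Pukrop, and Rodriguez Rasmussen gave a $(2-\frac1{24})$-approximation for this case and ruled out ratios below $9/8$.
We give a $7/4$-approximation in polynomial time and a $(3/2+\eps)$-approximation in quasi-polynomial time, and we prove that every ratio below $3/2$ is NP-hard to achieve.
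Hence $3/2$ is the exact threshold for quasi-polynomial time, unless all of NP can be solved in such time.
Whether it can be approached in polynomial time remains open.
We also show that without the interval structure every ratio below $8/5$ is NP-hard to achieve.
This improves the bound $3/2$ of Lenstra, Shmoys, and Tardos for restricted assignment and unrelated machines.
\end{abstract}

\section{Introduction}

In makespan minimization on unrelated machines, we are given $n$ jobs $\jobs$, $m$ machines $\machs$, and processing times $p_{ij}$.
We look for a schedule $\sigma:\jobs\to\machs$ that minimizes the largest load $\sum_{j\in\sigma^{-1}(i)}p_{ij}$.
In restricted assignment, job $j$ has a size $p_j$ and must be placed in a given set $\machs(j)$ of eligible machines.
For both problems, Lenstra, Shmoys, and Tardos~\cite{LST} gave a $2$-approximation and showed that ratios below $3/2$ are NP-hard to achieve.
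These have remained the best constants for polynomial time; see~\cite{SST} for a recent account.

\paragraph{Interval Restrictions.}
In the special case RAI, the machines are $1,\dots,m$ and each $\machs(j)$ is an interval $[\ell(j),r(j)]$.
Instances with two job sizes can be solved exactly~\cite{WS}, but Maack and Jansen~\cite{MJ} showed that there is no approximation scheme in general unless P=NP.
Maack, Pukrop, and Rodriguez Rasmussen~\cite{MPR} found the first constant ratio below $2$, namely $2-\frac1{24}$, and raised the lower bound to $9/8$.
In quasi-polynomial time, the best ratio so far was $11/6+\eps$, which Jansen and Rohwedder~\cite{JR} obtained for arbitrary restrictions.

\paragraph{Resource Restrictions and Low Rank.}
In RAR$(R)$, machines have capacity vectors and jobs have demand vectors in $R$ dimensions, and a job is eligible wherever its demands are met.
In LRS$(D)$, the matrix $(p_{ij})$ has rank at most $D$.
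RAI is contained in RAR$(2)$, and inapproximability results pass from RAR$(R)$ to LRS$(R+1)$~\cite{MJ}.
The known lower bounds are $8/7$ for RAR$(2)$ and $3/2$ for RAR$(3)$ and LRS$(3)$~\cite{MPR}.

\paragraph{Results.}
We prove the following.
\begin{itemize}
\item RAI has a polynomial time $7/4$-approximation (Section~\ref{sec:poly}).
\item RAI has a quasi-polynomial time $(3/2+\eps)$-approximation (Section~\ref{sec:quasi}).
\item Every ratio below $3/2$ is NP-hard for RAI, and hence for RAR$(2)$ (Section~\ref{sec:rai-hard}).
\item Every ratio below $8/5$ is NP-hard for restricted assignment, already for RAR$(8)$, and hence for LRS$(9)$ (Section~\ref{sec:ra-hard}).
\end{itemize}
The second and third results together determine the approximability of RAI in quasi-polynomial time, assuming that NP has no quasi-polynomial time algorithms.
Under the same assumption, the fourth shows that the interval case is strictly easier than the general one.
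We do not obtain a $(3/2+\eps)$-approximation in polynomial time.
There, the gap shrinks from $[\frac98,\frac{47}{24}]$ to $[\frac32,\frac74]$.

\paragraph{Related Work.}
Our first algorithm bounds the number of big jobs in each interval of machines, an idea from~\cite{Schwarz,WS} that is also central in~\cite{MPR}.
The new ingredient is a flow relaxation for which such bounds are sufficient as well as necessary.
The dynamic program in our second algorithm extends the earliest-deadline decomposition that Baptiste~\cite{Baptiste} and Baptiste, Chrobak, and D\"urr~\cite{BCD} used for energy minimization.
Rounding intervals at geometrically growing scales is a common device in quasi-polynomial algorithms.
Our reduction for RAI uses pairs of jobs on nested intervals, the pyramid trick of~\cite{MJ,MPR}, and encodes truth values by edge orientations, as in the hardness proof for graph balancing~\cite{EKS}.
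The last reduction combines the matching construction of~\cite{LST} with a hypergraph coloring theorem of Guruswami and Lee~\cite{GL}.

\section{Approximation Algorithms for Interval Restrictions}

This section proves two theorems.

\begin{theorem}\label{thm:poly}
There is a polynomial time $7/4$-approximation for RAI.
\end{theorem}

\begin{theorem}\label{thm:quasi}
For every fixed $\eps>0$, there is a $(3/2+\eps)$-approximation for RAI whose running time is $(nm)^{O(\log n)}$ times a polynomial in the input length.
\end{theorem}

Both algorithms treat certain big jobs as if they were as large as the optimum makespan.
These jobs then form a matching problem, which we solve exactly, and the remaining jobs are placed with some slack.

\paragraph{Preliminaries.}
As usual, we find the optimum makespan by binary search and scale it to $1$.
So it suffices to construct a schedule of the desired length under the assumption that one of makespan at most $1$ exists.
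In particular, all sizes are at most $1$.
For a set of jobs $J$ and an interval of machines $I$, let $p(J)=\sum_{j\in J}p_j$ and $J(I)=\{j\in J:\machs(j)\subseteq I\}$.
A job is \emph{private} if it has only one eligible machine.

We use Hall's theorem in the following form.
Suppose that each job may use the slots in some interval of a linear order.
Then the jobs can be given distinct slots if every interval has at least as many slots as there are jobs confined to it.
We also need the classical rounding theorem.

\begin{lemma}[\cite{LST,ST}]\label{lem:round}
A fractional assignment of jobs to eligible machines can be made integral in polynomial time, such that the load of each machine grows by at most the largest size of a job of which it had a positive share.
\end{lemma}

\subsection{Polynomial Time}\label{sec:poly}

Call a job \emph{small} if $p_j\le 1/2$, \emph{large} if $1/2<p_j\le3/4$, and \emph{huge} otherwise.
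Let $\hugejobs$ be the set of huge jobs.
We first select a set $B$ of machines for the huge jobs, and then place the other jobs fractionally into bins.
\begin{itemize}
\item Every machine has a \emph{base bin} of capacity $1/4$, which accepts the small jobs eligible on it.
\item Every machine outside $B$ also has an \emph{extra bin} of capacity $3/4$, which accepts the small and large jobs eligible on it.
\end{itemize}
The base bins do not depend on $B$, and the extra bins do not distinguish small from large jobs.
For this reason, the conditions on $B$ will involve only one interval at a time.

\paragraph{Selecting the Machines.}
Let $N(J)$ be the set of machines that are eligible for some \emph{small} job in $J$.
For an interval $I$, define
\[
d(I)=\max\bigl\{\,p(J)-\tfrac14|N(J)| \;:\; J\subseteq\jobs(I)\setminus\hugejobs\,\bigr\}\ \ge 0 .
\]
By the max-flow min-cut theorem, this is the volume left over when as much as possible of $\jobs(I)\setminus\hugejobs$ is put into base bins.
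So it can be computed in polynomial time.
We require
\begin{equation}\label{eq:system}
|\hugejobs(I)|\ \le\ |B\cap I|\ \le\ |I|-\bigl\lceil\tfrac43 d(I)\bigr\rceil\qquad\text{for every interval }I.
\end{equation}

\begin{lemma}
A set $B$ satisfying \eqref{eq:system} exists and can be found in polynomial time.
\end{lemma}
\begin{proof}
Take a schedule of makespan at most $1$, and let $B$ be the set of machines with a huge job.
The left inequality is clear.
For the right one, fix $J\subseteq\jobs(I)\setminus\hugejobs$ and consider the volume of $J$ on a machine $i\in I$.
If $i\in B$, it is below $1/4$ and consists of small jobs, so it is zero unless $i\in N(J)$.
If $i\notin B$ and $i\in N(J)$, it is at most $1/4+3/4$.
If $i\notin B$ and $i\notin N(J)$, it consists of at most one large job and is at most $3/4$.
Summing gives $p(J)\le\frac14|N(J)|+\frac34|I\setminus B|$, as required.

In the variables $y_i=|B\cap[1,i]|$, the conditions \eqref{eq:system} are difference constraints with integral bounds.
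Those for single machines imply $0\le y_i-y_{i-1}\le1$.
An integral solution is found by a shortest path computation.
\end{proof}

\paragraph{Placement of the Jobs.}
It remains to turn $B$ into a schedule.

\begin{lemma}
Given $B$ satisfying \eqref{eq:system}, a schedule of makespan at most $7/4$ can be found in polynomial time.
\end{lemma}
\begin{proof}
By Hall's theorem, the huge jobs can be matched to distinct eligible machines of $B$.
Now let $J$ be any set of jobs that are not huge, and split $\bigcup_{j\in J}\machs(j)$ into maximal intervals.
Each job of $J$ is confined to one of them, and for each such interval $I$ we have
\[
p(J(I))\le \tfrac14|N(J(I))|+d(I)\le\tfrac14|N(J(I))|+\tfrac34|I\setminus B|.
\]
The right side is the capacity of those bins in $I$ that accept some job of $J$.
By the max-flow min-cut theorem, all small and large jobs therefore fit fractionally into the bins.
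We round this assignment with Lemma~\ref{lem:round}.
A machine in $B$ has shares of small jobs only, so with its huge job its load is at most $1+1/4+1/2$.
Every other machine has load at most $1+3/4$.
\end{proof}

This proves Theorem~\ref{thm:poly}.

\subsection{Quasi-Polynomial Time}\label{sec:quasi}

We show that some schedule of makespan $3/2$ has a short description at every machine, and then search for such a schedule by dynamic programming.

\paragraph{Simplifying the Instance.}
Let $1/\eps\ge2$ be an integer, and call a job \emph{tiny} if $p_j<\eps^2$.
For each machine $i$, order the tiny jobs with $\ell(j)=i$ by nondecreasing $r(j)$.
Cut this sequence into bundles $G_1,G_2,\dots$, closing a bundle as soon as its size reaches $\eps$.
Set $G_1$ aside for machine $i$.
Replace each later bundle by one job of size $\eps$, eligible on the machines common to its members.
Round the sizes of the jobs that are not tiny down to multiples of $\eps^3$.

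The job replacing $G_x$ is eligible wherever a member of $G_{x-1}$ is, and $p(G_{x-1})\ge\eps$.
It can thus be spread fractionally over the space that $G_{x-1}$ occupies in an optimal schedule.
By Lemma~\ref{lem:round}, the new instance has a schedule of makespan at most $1+\eps$.
Conversely, a schedule of makespan $C$ for the new instance gives one of makespan at most $(1+\eps)C+2\eps$ for the original.

We scale once more, by $1/(1+\eps)$.
It then suffices to reach makespan $3/2$ under the following assumptions: there are at most $K=\eps^{-3}$ distinct sizes, all sizes lie in $[1/c,1]$ for $c=2\eps^{-2}$, and a schedule of makespan at most $1$ exists.
We treat $K$ and $c$ as constants.

\paragraph{Labeled Schedules.}
A \emph{label} is a pair $(p,X)$ of a job size and an interval of machines.
It \emph{suits} job $j$ if $p=p_j$ and $X\subseteq\machs(j)$.
A \emph{labeled schedule} is a schedule $\sigma$ with the following additional data and properties.
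\begin{itemize}
\item Each job $j$ is either \emph{free} or carries a label $(p,X)$ that suits it, with $\sigma(j)\in X$.
\item Each machine holds at most one free job.
\item The labeled jobs on a machine have total size at most $3/2$, and at most $1/2$ if the machine holds a free job.
\end{itemize}
Its makespan is at most $3/2$.
Free jobs may be rearranged among their machines without regard to size, and jobs with the same label are interchangeable.
The \emph{width} is the maximum, over all machines $i$, of the number of distinct labels carried by jobs eligible on $i$.

\begin{lemma}\label{lem:structure}
There is a labeled schedule of width $O(\log n)$.
\end{lemma}

The next three paragraphs prove this lemma.
We start from a schedule $\sigma$ of makespan at most $1$, which has at most $c$ jobs per machine.

\paragraph{Choosing the Free Jobs.}
Call a job \emph{big} if $p_j>1/2$ and \emph{small} otherwise.
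A machine $a$ is \emph{soft} if it holds a big job, say of size $s$, and a non-private small job of size greater than $s-1/2$.
For each soft machine $a$, fix such a small job $e(a)$ and let $q_a$ be its size.
Also fix a machine $h(a)\in\{a-1,a+1\}$ on which $e(a)$ is eligible.

A big job $j$ is \emph{anchored at} a soft machine $a$ if
\[
\sigma(j)\in\{a,h(a)\}\quad\text{and}\quad p_j<\tfrac12+q_a .
\]
In particular, the big job on a soft machine is anchored at that machine.
The big jobs that are not anchored anywhere are declared free.
All other jobs are called \emph{bound}.
We replace each bound job $j$ by a \emph{slot} of size $p_j$ on $\sigma(j)$.
The \emph{weight} of a machine is the total size of its slots, plus $1$ if it holds a free job.
Initially all weights are at most $3/2$, since free jobs are big.

\paragraph{Creating Spare Slots.}
For a non-private bound job $j$, we define the operation of \emph{duplicating} $j$.
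\begin{itemize}
\item If $j$ is small, add a spare slot of size $p_j$ on $\sigma(j)$.
\item If $j$ is big, take a machine $a$ at which it is anchored. Move the slot of $e(a)$ from $a$ to $h(a)$, and add a spare slot of size $p_j$ on $a$.
\end{itemize}
Only machines at distance at most $1$ from $\sigma(j)$ are affected.

\begin{claim}\label{cl:duplicate}
After a single duplication, all weights are at most $3/2$.
\end{claim}
\begin{proof}
In the second case, machine $a$ holds no free job, and its new weight is at most $1-q_a+p_j<3/2$.
Any other affected machine $i$ gains one slot of some size $q\le1/2$.
If $i$ holds no free job, its weight is at most $1+q$.
Suppose that it holds a free job of size $s$.
Then $q\le s-1/2$, for otherwise this job would be anchored: at $i$ in the first case, and at $a$ in the second.
Hence the weight of $i$ is at most $1+(1-s)+(s-1/2)=3/2$.
\end{proof}

For each size $p$, list the non-private bound jobs of that size as $j_1,j_2,\dots$ such that their machines $i_x=\sigma(j_x)$ are nondecreasing.
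Cut each list into \emph{runs} of $g=10c$ consecutive jobs, ignoring an incomplete last run.
Join two jobs from the runs, of any sizes, by an edge if their machines are at distance at most $2$.
This graph has maximum degree less than $5c$.

A theorem of Haxell~\cite{Haxell} states that if the vertices of a graph of maximum degree at most $\Delta$ are partitioned into classes of size at least $2\Delta$, then some independent set meets every class.
We can therefore select one job from each run such that the corresponding duplications affect pairwise disjoint sets of machines.
We perform all of them.
By Claim~\ref{cl:duplicate}, all weights remain at most $3/2$.

Give the slot of $j_x$, and its spare slot if there is one, the \emph{index} $x$.
A slot with index $x$ lies on a machine at distance at most $1$ from $i_x$.

\paragraph{Choosing the Labels.}
Fix a size $p$.
The set $R_x=\{y:i_y\in\machs(j_x)\}$ is an interval of indices containing $x$.
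Let $\lambda=8cg+4c$, and call $j_x$ \emph{short} if $|R_x|<\lambda$ and \emph{long} otherwise.

Short jobs and private bound jobs return to their own slots.
These slots are on eligible machines even if they have been moved.
If the slot is on machine $i$, the job receives the label $(p,\{i\})$.

The \emph{level} of a long job $j_x$ is the integer $t\ge0$ with $\lambda2^t\le|R_x|<\lambda2^{t+1}$.
Delete the first $c$ and the last $c$ indices of $R_x$.
The \emph{core} $C_x$ is the union of all blocks $\{z2^t+1,\dots,(z+1)2^t\}$, $z\in\mathbb Z$, contained in what remains.
At each end of $R_x$, at most $c+2^t\le2c2^t$ indices are lost.
Hence $|C_x|\ge8cg2^t$, and the loss at each end is at most $|C_x|/(4g)$.

If $C_x=[u,v]$, we give $j_x$ the label $(p,[i_u-1,i_v+1])$.
No machine holds $c+1$ jobs, so $i_{u-c}\le i_u-1$ and $i_{v+c}\ge i_v+1$.
As $u-c$ and $v+c$ lie in $R_x$, the label suits $j_x$.
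Moreover, its interval contains every slot with index in $C_x$.

\begin{claim}
The long jobs of size $p$ can be assigned to distinct unoccupied slots of size $p$ such that each job $j_x$ gets a slot with index in $C_x$.
\end{claim}
\begin{proof}
We check Hall's condition for an index interval $Y$ that contains at least one core, so that $|Y|\ge4g$.
If $C_x\subseteq Y$, then $x$ lies in $Y$ or within distance $|Y|/(4g)$ of it.
Each long job with $x\in Y$ contributes its own slot, which is unoccupied.
At most $|Y|/(2g)$ further jobs have their cores in $Y$.
On the other hand, $Y$ contains at least $|Y|/g-2\ge|Y|/(2g)$ complete runs, and each of them contributes a spare slot.
\end{proof}

Discarding the unused slots, we obtain a labeled schedule.
To bound its width, fix a machine $i$ and a size $p$, and let $y$ be the number of indices $x$ with $i_x<i$.
If $j_x$ is eligible on $i$, then $R_x$ contains $y$ or $y+1$.
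So at most $2\lambda$ short jobs are eligible on $i$.
The cores of the level $t$ jobs eligible on $i$ all lie within $4\lambda+2$ consecutive blocks, so these jobs carry at most $(4\lambda+2)^2$ labels.
Private jobs add one label.
There are $K$ sizes and at most $1+\log_2n$ levels, which proves Lemma~\ref{lem:structure}.

\paragraph{Dynamic Program.}
The construction above is needed only for existence.
The following lemma is the algorithm.

\begin{lemma}\label{lem:dp}
If a labeled schedule of width at most $w$ exists, then a schedule of makespan at most $3/2$ can be found in time $(nm)^{O(w)}$.
\end{lemma}
\begin{proof}
Number the jobs such that $r(1)\le\dots\le r(n)$.
A \emph{state} is a tuple $(a,b,k,f)$ with $1\le a\le b+1\le m+1$, $0\le k\le n$, and $f\in\{0,1\}$.
It concerns the machines $[a,b]$ and the jobs
\[
J(a,b,k)=\{j\le k: a\le\ell(j)\le b\}.
\]
The value $f=1$ means that machine $b$ is reserved for a free job from outside this set.

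A \emph{partial solution} for the state consists of two parts.
First, each job of $J(a,b,k)$ either gets a label that suits it or is placed as a free job on an eligible machine in $[a,b-f]$, with at most one free job per machine.
Second, each machine $i\in[a,b]$ gets a \emph{filling}, that is, a multiset of labels $(p,X)$ with $i\in X$.
The sizes in a filling sum to at most $3/2$, and to at most $1/2$ if $i$ has a free job or is reserved.

The \emph{balance} of a partial solution is a vector indexed by labels.
Its entry for a label is the number of jobs carrying it minus the number of its occurrences in fillings.
A partial solution for $(1,m,n,0)$ with balance $0$ yields a schedule of makespan at most $3/2$: we assign the jobs of each label to its occurrences in any order.

For each state we compute a table of balances, each stored with one partial solution.
Balances with more than $2w$ nonzero entries are discarded.
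We use the first applicable rule.
\begin{enumerate}
\item If $a=b+1$, there is only the empty solution.
\item If $k=0$ or $r(k)<b$, extend an entry for $(a,b-1,k,0)$ by any filling of $b$ permitted by $f$.
\item If $\ell(k)\notin[a,b]$, copy the table of $(a,b,k-1,f)$.
\item Otherwise, try all of the following. Either give job $k$ a label that suits it and extend an entry for $(a,b,k-1,f)$. Or place $k$ as a free job on a machine $t\in[\ell(k),b-f]$ and combine entries for $(a,t,k-1,1)$ and $(t+1,b,k-1,f)$.
\end{enumerate}
Each rule produces valid partial solutions.
In rule~4, note that $r(k)\ge b$, so $t$ is eligible for $k$.
There are $O(m^2)$ labels, a filling has at most $2c$ members, and the entries of a balance have absolute value at most $n+2cm$.
This gives the stated running time.

It remains to show that the table of $(1,m,n,0)$ contains the balance $0$.
Among the labeled schedules of width at most $w$, let $\sigma$ maximize $\sum_j j\,\sigma(j)$.
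Then
\begin{equation}\label{eq:edf}
\text{if $j<k$ are free and $\ell(j)\le\sigma(k)$, then $\sigma(j)<\sigma(k)$.}
\end{equation}
Indeed, otherwise $\ell(j)\le\sigma(k)<\sigma(j)\le r(j)\le r(k)$, and swapping the two jobs increases the sum.

Call a state with $a\le b$ \emph{consistent} if
\begin{enumerate}
\item[(i)] $r(j)\ge b$ for all $j>k$;
\item[(ii)] the free jobs in $J(a,b,k)$ are exactly the free jobs that $\sigma$ places on $[a,b-f]$; and
\item[(iii)] if $f=1$, then $\sigma$ places a free job on $b$.
\end{enumerate}
For such a state, $\sigma$ induces a partial solution, in which each machine is filled with the labels of its jobs.

The induced balance has at most $2w$ nonzero entries.
To see this, consider a label $(p,X)$ that is carried by no job eligible on $a$ or on $b$.
The intervals of all jobs carrying it contain $X$ and avoid $a$ and $b$.
So either all of them lie in $[a+1,b-1]$, or all of them are disjoint from $[a,b]$.
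In the first case, all these jobs belong to $J(a,b,k)$ by (i) and are placed in $[a,b]$.
In the second case, none of them belongs to $J(a,b,k)$ or is placed in $[a,b]$.
Either way the entry is zero.

Finally, following the choices of $\sigma$ leads from a consistent state only to consistent or empty states.
In rule~2, no job of $J(a,b,k)$ is eligible on $b$, so by (ii) machine $b$ holds a free job only if $f=1$.
In rules~3 and~4, condition (i) persists because $r(k)\ge b$.
If $k$ is free in rule~4, take $t=\sigma(k)$.
Among the remaining free jobs of $J(a,b,k)$, those with $\ell(j)\le t$ lie to the left of $t$ by \eqref{eq:edf}, and all others lie to its right.
Thus (ii) holds for both parts.
By induction, the table of every consistent state contains its induced balance.
The state $(1,m,n,0)$ is consistent and has induced balance $0$.
\end{proof}

Lemmas~\ref{lem:structure} and~\ref{lem:dp} give makespan at most $\frac32(1+\eps)^2+2\eps$ for the original instance.
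Rescaling $\eps$ proves Theorem~\ref{thm:quasi}.

\section{Complexity Results}

We give two independent reductions, one for interval restrictions and one for general restrictions.
A \emph{private load} on a machine is a job eligible only there.

\subsection{Interval Restrictions}\label{sec:rai-hard}

We reduce from planar monotone 3-SAT, which is NP-hard by de Berg and Khosravi~\cite{BK}.
The input is a formula with at most three literals per clause and a plane drawing of its variable--clause incidence graph.
The variables lie on a line.
Each clause has either only positive literals and lies above the line, or only negative literals and lies below it.
We use only one consequence: around each variable, the edges of its negative occurrences are consecutive.
By repeating literals and drawing parallel edges, we may assume that each clause has exactly three edges.

Fix an integer $q\ge2$, and call a schedule \emph{good} if its makespan is at most $3q-2$.
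Our instance will have a schedule of makespan $2q$ if the formula is satisfiable, and no good schedule otherwise.
Information is carried by \emph{tokens}.
A \emph{light} token has size $q$ and weight $1$, and a \emph{heavy} token has size $2q$ and weight $2$.
In a good schedule, a machine holds tokens of total weight at most $2$.

\paragraph{Ports.}
The key gadget has room for tokens of weight $3$, and yet a single job of size $2q$ blocks it completely.
A \emph{ramp} consists of consecutive machines $M_0,\dots,M_q$, in either direction.
For $k=1,\dots,q$, machine $M_k$ has a private load of $q-k$, and there is a job $c_k$ of size $q+k-1$ eligible on $M_{k-1}$ and $M_k$.

A \emph{port} is a block of consecutive machines, divided into a left and a right \emph{half}.
There are three kinds.
\begin{itemize}
\item In a \emph{straight} port, both halves are ramps, and their machines $M_0$ are adjacent. A \emph{blocker} job of size $2q$ is eligible on these two machines.
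\item In a \emph{turning} port, both halves are single machines. One job of size $q$ is eligible on both.
\item In a \emph{wide} port, one half is a single machine $A$ with no jobs of its own, and the other half is a straight port $S$.
\end{itemize}
The jobs just listed are not counted as tokens.
A token will be eligible either on all of a ramp or on none of it.

\begin{claim}\label{cl:ports}
In a good schedule, a straight or turning port holds tokens of total weight at most $3$, and a wide port at most $5$.
The tokens in a straight port all lie in the same half.
A heavy and a light token in a turning port lie in different halves.

Conversely, with loads at most $2q$, a straight port can hold three light tokens, or a heavy and a light one, in either half.
A turning port can hold a heavy token in either half and a light token in the other.
\end{claim}
\begin{proof}
The statements on turning ports are immediate, and the bound for wide ports follows from that for straight ports.
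In a ramp, a machine $M_k$ with $k\ge1$ that holds $c_k$ or $c_{k+1}$ has load at least $2q-1$.
In a good schedule, it therefore holds no further job of size at least $q$.

If $c_1$ is on $M_1$, it follows that every $c_k$ is on $M_k$, and only $M_0$ can hold tokens.
This happens in the ramp containing the blocker, so that ramp holds no token at all.
In the other ramp, it leaves room for weight at most $2$.
If instead $c_1$ is on $M_0$, then $M_0$ holds at most one light token.
The jobs $c_2,\dots,c_q$ then occupy all but one of $M_1,\dots,M_q$, and the remaining machine holds weight at most $2$.

For the converse, put every $c_k$ on $M_k$ in the ramp with the blocker, and on $M_{k-1}$ in the other ramp.
In the latter, $M_0$ has room $q$ and $M_q$ has room $2q$.
\end{proof}

\paragraph{Machines and Order.}
We first rearrange the incidence graph along a line.
Take a polygonal drawing in which the vertices have distinct $x$-coordinates, and a horizontal line below it.
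For each vertex, push a thin vertical finger out of this line until its tip touches the vertex.
Close to the vertex, the finger may wind around it, crossing some incident edges.
Thus we can prescribe the angle between consecutive edges in which it arrives.
At a variable, we choose the angle from which, in clockwise order, the negative edges come first.

The deformed line is a simple curve through all vertices that crosses edges polynomially often.
We straighten it and call the crossing points \emph{relays}.
Each edge is now a path of \emph{arcs} through relays.
Every arc is an \emph{upper} or a \emph{lower} arc, according to its side of the line, and arcs on the same side do not cross.
Each relay has one upper and one lower arc, while all arcs at a vertex are upper arcs.
We split each vertex into consecutive points, one for each of its arcs, keeping the arcs noncrossing.
At a variable, the points of negative edges then lie to the left of the points of positive edges.

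Each point is replaced by a port, and this defines the order of all machines.
A half of a port \emph{faces} an incident arc if it lies on the side toward the other end of that arc.
The middle point of each clause becomes a wide port in which $A$ faces the upper arc.
For each other point, we \emph{mark} one half:
\begin{itemize}
\item at a relay, the half that does not face the lower arc;
\item at a variable, the left half for a negative edge and the right half for a positive edge;
\item at a clause, the left half of the first port and the right half of the third port.
\end{itemize}
We make this port straight if its marked half faces its upper arc, and turning otherwise.
By Claim~\ref{cl:ports}, if such a port holds a heavy and a light token in a good schedule, then
\begin{equation}\label{eq:mark}
\text{the heavy token's half faces the upper arc}\iff\text{the light token's half is marked.}
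\end{equation}
Both arrangements satisfying \eqref{eq:mark} are possible with loads at most $2q$.

\paragraph{Jobs, Sizes, and Eligibilities.}
We specify each token by the two ends of its interval, which are included.
\begin{itemize}
\item Each arc has two tokens, heavy for an upper arc and light for a lower arc.
The \emph{inner} token extends from the facing half of one end to the facing half of the other.
The \emph{outer} token extends from one end port to the other and covers both completely.
\item A variable with ports $P_1,\dots,P_d$ has $d$ light tokens.
For $s<d$, the \emph{link} $s$ extends from the right half of $P_s$ to the left half of $P_{s+1}$.
The last token covers all $d$ ports.
\item A clause with ports $P_1,P_2,P_3$, where $P_2$ consists of $A$ and $S$, has five light tokens.
Token $u_1$ extends from the right half of $P_1$ to the left half of $S$, and $u_3$ from the right half of $S$ to the left half of $P_3$.
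Tokens $o_1$, $o_2$, and $o_3$ cover $P_1\cup P_2$, $P_2$, and $P_2\cup P_3$, respectively.
\end{itemize}

\paragraph{Analysis.}
The next three claims concern an arbitrary good schedule.

\begin{claim}\label{cl:count}
Every port holds exactly one heavy token, and every port that is not wide holds exactly one light token.
The light tokens of lower arcs lie in relays.
\end{claim}
\begin{proof}
A port that is not wide holds at most one heavy token.
The ports of a clause hold weight at most $11$, including the five light tokens of the clause, so they hold at most three heavy tokens.
The upper arcs form a perfect matching of the ports, so there are as many heavy tokens as ports.
Hence all these bounds are attained.

Suppose that the wide port $P_2$ of a clause holds two heavy tokens.
By symmetry, assume that the third is in $P_1$.
Together with $u_1,o_1,o_2$, this gives weight $9$ in $P_1\cup P_2$, exceeding the bound $8$.
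Since $P_2$ cannot hold three heavy tokens, every port holds exactly one.

The light tokens of each variable and each clause now use up all remaining weight in its ports.
The tokens of the lower arcs must therefore lie in relays.
There are as many of them as relays, and each relay holds at most one.
\end{proof}

\begin{claim}\label{cl:arcs}
The two tokens of each arc lie in its two end ports, one in each.
\end{claim}
\begin{proof}
We use induction on the length of the arc.
Every port strictly between the ends of an upper arc belongs to a shorter upper arc, and so holds a heavy token of that arc.
By Claim~\ref{cl:count}, only the two ends are available, each for one heavy token.
The same argument applies to lower arcs, with relays and light tokens.
\end{proof}

We say that an arc \emph{charges} the end port containing its inner token.

\begin{claim}\label{cl:charge}
No relay is charged by both of its arcs.
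No variable has both a charged negative port and a charged positive port.
No clause has three charged ports.
\end{claim}
\begin{proof}
If a relay is charged by its upper arc, then by \eqref{eq:mark} its light token lies in the marked half.
The inner token of its lower arc is not eligible there.

Suppose that a negative port $P_s$ and a positive port $P_t$ of a variable are charged, so $s<t$.
By \eqref{eq:mark}, the light token of $P_s$ is in its left half and that of $P_t$ in its right half.
The $t-s$ links $s,\dots,t-1$ must then lie in the $t-s-1$ ports in between, contradicting Claim~\ref{cl:count}.

Suppose that all ports of a clause are charged.
By \eqref{eq:mark}, $u_1$ is not in $P_1$ and $u_3$ is not in $P_3$.
Machine $A$ holds a heavy token, so neither of them is on $A$.
Hence $u_1$ is in the left half of $S$ and $u_3$ is in its right half, contradicting Claim~\ref{cl:ports}.
\end{proof}

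\begin{theorem}\label{thm:rai-hard}
For every $\alpha<3/2$, it is NP-hard to approximate RAI, and hence RAR$(2)$, within a factor of $\alpha$.
\end{theorem}
\begin{proof}
Suppose that there is a good schedule.
Set a variable to true if and only if one of its positive ports is charged.
An edge with $t$ arcs has $t-1$ relays, each charged at most once, so it charges its variable port or its clause port.
By Claim~\ref{cl:charge}, every clause has an edge that charges its variable port, and the literal of this edge is true.
So the formula is satisfiable.

Conversely, take a satisfying assignment and select one edge with a true literal for each clause.
Along selected edges, let every arc charge its end toward the variable.
Along all other edges, let it charge its end toward the clause.
Outer tokens go to the opposite ends.
In each port that is not wide, we will place one light token, and we use the marked half whenever the port is charged by its upper arc.
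The heavy token then goes to the half given by \eqref{eq:mark}.
It is eligible there, since outer tokens are eligible on both halves.

Each relay is charged exactly once.
If it is charged by its upper arc, its light token is an outer token and goes to the marked half.
Otherwise its light token goes to the half facing the lower arc.

At a true variable, only positive ports are charged.
We put link $s$ in the right half of $P_s$ and the last token in the right half of $P_d$.
At a false variable, only negative ports are charged.
We put link $s$ in the left half of $P_{s+1}$ and the last token in the left half of $P_1$.

At a clause, exactly one port is not charged.
\begin{itemize}
\item If it is $P_1$, put $u_1$ in the right half of $P_1$ and $o_3$ in the right half of $P_3$.
Put the heavy token of $P_2$ on $A$, and put $u_3,o_1,o_2$ in the right half of $S$.
The case of $P_3$ is the mirror image.
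\item If it is $P_2$, put $o_1$ in the left half of $P_1$ and $o_3$ in the right half of $P_3$.
If $A$ lies to the left of $S$, put $u_1$ and $o_2$ on $A$, and put $u_3$ and the heavy token in the right half of $S$.
Otherwise use the mirror image.
\end{itemize}
By Claim~\ref{cl:ports}, this gives makespan $2q$.
All sizes are integral, so it is NP-hard to distinguish makespan $2q$ from makespan at least $3q-1$.
Choose $q$ such that $(3q-1)/(2q)>\alpha$.
\end{proof}

\subsection{General Restrictions}\label{sec:ra-hard}

This reduction uses two known gap problems.
\begin{itemize}
\item \emph{Three-dimensional matching} (Petrank~\cite{Petrank}).
There are constants $\beta$ and $\delta>0$ for which the following is NP-hard.
Given disjoint sets $U_1,U_2,U_3$ of size $N$ and triples $\mathcal T\subseteq U_1\times U_2\times U_3$, with each element in at least one and at most $\beta$ triples, distinguish whether there is a perfect matching or every matching has size at most $(1-\delta)N$.
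\item \emph{Hypergraph coloring} (Guruswami and Lee~\cite{GL}, with their parameter $Q$ set to $k$).
For every $k\ge2$, the following is NP-hard.
Given a $k^2$-uniform hypergraph, distinguish whether some $k$-coloring uses every color at least $k-1$ times in every hyperedge, or every $k$-coloring has a monochromatic hyperedge.
In the first case, each color occurs at most $k^2-(k-1)^2<2k$ times in each hyperedge.
\end{itemize}
Starting from one formula, we produce an instance of each problem.
Then either both are yes-instances or both are no-instances.

The matching instance gives a set of machines that needs load $2$ in the first case and load $3$ in the second.
The hypergraph controls an additional load on these machines.
It is $3$ on almost all of them in the first case, and $5$ on all machines of some copy in the second.

\paragraph{Machines.}
Let $k\ge3$, $u=\lceil\beta N/k^2\rceil$, $u'=\lceil2u/(k-2)\rceil$, and $s=k^2u'$.
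Then $s\le2\beta N/(k-2)+O(k^2)$.
We fix $k$ large enough that $3s<\delta N$ for all large $N$.
Taking disjoint copies of the matching instance, we may assume that $N$ is large.

For each hyperedge $e$ and color $\gamma$, we create a \emph{copy} $(e,\gamma)$.
It has one machine for each triple and $s$ \emph{spare} machines.
We distribute these among the $k^2$ vertices of $e$, so that each vertex gets at most $u$ triple machines and exactly $u'$ spare machines.

For a vertex $v$ and a color $\gamma$, let $M_1,\dots,M_t$ be all machines given to $v$ in copies of color $\gamma$.
With new machines $M'_0,\dots,M'_t$, they form the \emph{chain}
\[
M'_0,\ M_1,\ M'_1,\ M_2,\ \dots,\ M_t,\ M'_t
\]
of $(v,\gamma)$.

\paragraph{Jobs, Sizes, and Eligibilities.}
\begin{itemize}
\item Each copy has the following \emph{matching jobs}, as in~\cite{LST}.
An element of $U_1$ lying in $z$ triples has $z-1$ jobs of size $2$.
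An element of $U_2\cup U_3$ has one job of size $1$.
These jobs are eligible on the machines of the triples containing their element and on all spare machines of the copy.
\item In each chain and for $x=1,\dots,t$, a job of size $5$ is eligible on $M'_{x-1}$ and $M_x$, and a job of size $3$ is eligible on $M_x$ and $M'_x$.
\item Each vertex has a \emph{root job} of size $5$, eligible on the first machines of its $k$ chains.
\end{itemize}

\paragraph{Analysis.}
We treat the two cases in turn.

\begin{claim}
For yes-instances, there is a schedule of makespan $5$.
\end{claim}
\begin{proof}
Take the promised coloring.
If $v$ has color $\gamma$, put its root job on the first machine of the chain of $(v,\gamma)$, and put every job of this chain on the later of its two machines.
In all other chains, put every job on the earlier machine.
Each machine now holds at most one job.

In a copy $(e,\gamma)$, the machines given to vertices of color $\gamma$ have load $5$, and we call them \emph{blocked}.
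The other machines have load $3$.
A perfect matching gives a schedule of the matching jobs with load $2$ on each triple machine: matched triples take their two unit jobs, and the others take a job of size $2$.
At most $2ku$ triple machines are blocked, while at least $(k^2-2k)u'\ge2ku$ spare machines are not.
We move the matching jobs of each blocked triple machine to its own unblocked spare machine.
\end{proof}

\begin{claim}
For no-instances, every schedule has makespan at least $8$.
\end{claim}
\begin{proof}
Suppose that a schedule has makespan at most $7$.
Color each vertex according to the chain in which its root job lies.
A job of size $5$ cannot share a machine with a job of size $3$ or $5$.
By induction along such a chain, each of its machines $M_x$ therefore holds a job of size $5$.

Some hyperedge $e$ is monochromatic, say in color $\gamma$.
Every machine of the copy $(e,\gamma)$ then holds a job of size $5$, and hence matching jobs of total size at most $2$.

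The matching jobs of this copy have total size $2|\mathcal T|$, of which at most $2s$ is on spare machines.
So on at least $|\mathcal T|-2s$ triple machines, their size is exactly $2$.
There are only $|\mathcal T|-N$ jobs of size $2$, so at least $N-2s$ triple machines hold both of their unit jobs.
These triples are disjoint in $U_2$ and $U_3$.
An element $a\in U_1$ lies in at most $1+s_a$ of them, where $s_a$ is the number of its jobs on spare machines.
Since $\sum_as_a\le s$, deleting at most $s$ triples leaves a matching.
It has size at least $N-3s>(1-\delta)N$, a contradiction.
\end{proof}

\begin{theorem}
For every $\alpha<8/5$, it is NP-hard to approximate restricted assignment within a factor of $\alpha$.
The same holds for RAR$(8)$ and LRS$(9)$.
\end{theorem}
\begin{proof}
The two claims give the first statement.
For the second, we use four linear orders of the $m$ machines.
In the first, the chains are listed one after another.
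In the other three, each copy is consecutive, and its triple machines are sorted by their element of $U_1$, $U_2$, and $U_3$, respectively, followed by its spare machines.
In the second order, we also make the first machines of the $k$ chains of each vertex consecutive.
Apart from the spare machines for matching jobs, the eligible set of each job is now an interval $[a,b]$ in one of the orders.

Each order gets two resources.
The job demands $a$ and $m-b$ of the two resources of its order and nothing else.
The machine at position $x$ has capacities $x$ and $m-x$.
The only exception is a spare machine in the last three orders: if its copy occupies the positions $[x,y]$, it has capacities $y$ and $m-x$.
This produces exactly the required eligible sets.
The bound for LRS$(9)$ follows from the relation between the two problems in~\cite{MJ}.
\end{proof}

\section{Conclusion}

Theorems~\ref{thm:quasi} and~\ref{thm:rai-hard} identify $3/2$ as the threshold for interval restrictions in quasi-polynomial time.
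The main remaining question is whether ratio $3/2+\eps$ is possible in polynomial time.
Our dynamic program is polynomial for constant width, but Lemma~\ref{lem:structure} spends a constant number of labels on each of logarithmically many levels.
It would also be interesting to find the least number of resources, and the least rank, at which the hardness exceeds $3/2$.
For general restricted assignment, the polynomial time threshold now lies between $8/5$ and $2$.

\end{document}
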